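\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\sN}{\mathscr N}
\newcommand{\sE}{\mathscr E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title{\bf Near-critical percolation on nonamenable graphs:\\ Exact asymptotics for finite clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
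\maketitle

\begin{abstract}
We compute the asymptotic distribution of the volume and the intrinsic radius of a finite cluster $K$ in near-critical bond percolation on any quasi-transitive graph with $p_c<p_{2\to2}$. By a recent theorem of OpenAI, this covers every nonamenable quasi-transitive graph. We prove that
\[
\bP_p(|K|=n)=\bigl(A(p)+O(1/n)\bigr)\,n^{-3/2}e^{-\zeta(p)n}
\]
uniformly in a neighbourhood of $p_c$, with $A$ and $\zeta$ analytic and with a complete expansion in powers of $1/n$. We also prove that
\[
\bP_p(r\le\Rad(K)<\infty)\sim B\,\frac{\kappa(p)}{e^{\kappa(p)r}-1}
\]
as $r\to\infty$ and $p\to p_c$ at arbitrary relative rates. Here $\zeta(p)\sim c_1|p-p_c|^2$ and $\kappa(p)\sim c_2|p-p_c|$, with the same constants on both sides of $p_c$. This sharpens estimates of Hutchcroft, which hold up to constants in the exponent. An example shows that the volume asymptotics cannot be extended to all $p$.
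\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite simple graph that is \textbf{quasi-transitive}, meaning that its automorphism group has finitely many orbits on $V$. We write $\bP_p$ for the law of \textbf{Bernoulli bond percolation} $\omega$ with parameter $p$, and $p_c$ for the critical probability. The cluster of $v$ is denoted $K_v$. Its \textbf{volume} $|K_v|$ is its number of vertices, and its \textbf{intrinsic radius} $\Rad(K_v)$ is the greatest distance from $v$ in the graph metric of the cluster.

Let $T_p(x,y)=\bP_p(x\leftrightarrow y)$, and let $p_{2\to2}$ be the supremum of the parameters for which $T_p$ is bounded on $L^2(V)$. Under the \textbf{$L^2$ boundedness condition} $p_c<p_{2\to2}$, studied in \cite{H20}, Hutchcroft \cite[Theorems 1.1 and 1.2]{H22} proved that
\begin{equation}\label{eq:H}
\begin{split}
\bP_p(n\le|K_v|<\infty)&\asymp n^{-1/2}\exp\bigl[-\Theta(|p-p_c|^2n)\bigr],\\
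\bP_p(r\le\Rad(K_v)<\infty)&\asymp r^{-1}\exp\bigl[-\Theta(|p-p_c|r)\bigr]
\end{split}
\end{equation}
for $p$ near $p_c$. This made quantitative the exponential decay established by Hermon and Hutchcroft \cite{HH}. A recent preprint of OpenAI \cite{OA} proves that $p_c<p_{2\to2}$ on every nonamenable quasi-transitive graph, so that \eqref{eq:H} holds throughout this class.

The constants hidden in the exponents of \eqref{eq:H} are different in the upper and lower bounds. Outside the scaling window, the bounds are therefore exponentially far apart. On a regular tree one can do much better, because the generating function of the cluster satisfies a closed equation. The purpose of this paper is to obtain asymptotics of the same form on all graphs to which \eqref{eq:H} applies.

\subsection{Statement of results}

Our first theorem is a local limit theorem that is uniform across the phase transition.

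\begin{thm}[Volume of finite clusters]\label{thm:volume}
Let $G$ be an infinite, connected, locally finite, quasi-transitive graph with $p_c<p_{2\to2}$. There exist $\delta>0$ and real-analytic functions $\zeta$ and $A_{v,0},A_{v,1},\ldots$ on $(p_c-\delta,p_c+\delta)$ such that, for each $k\ge1$,
\[
\bP_p(|K_v|=n)=n^{-3/2}e^{-\zeta(p)n}\Biggl[\sum_{j=0}^{k-1}\frac{A_{v,j}(p)}{n^j}+O_k(n^{-k})\Biggr]
\]
uniformly in $n\ge1$, $v\in V$ and $|p-p_c|<\delta$. Moreover $A_{v,0}>0$ and $\zeta(p_c)=\zeta'(p_c)=0<\zeta''(p_c)$.
\end{thm}

\begin{thm}[Radius of finite clusters]\label{thm:radius}
Under the same hypotheses there exist constants $B_v,c>0$ and a function $\kappa$, with $\kappa(p_c)=0$ and $\kappa(p)\sim c|p-p_c|$, such that
\[
\bP_p(r\le\Rad(K_v)<\infty)=\bigl(B_v+o(1)\bigr)\frac{\kappa(p)}{e^{\kappa(p)r}-1}\qquad\text{as }(p,r)\to(p_c,\infty).
\]
The fraction is read as $1/r$ at $p_c$. The restriction of $\kappa$ to either side of $p_c$ extends analytically to a neighbourhood of $p_c$.
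\end{thm}

No relation between $p$ and $r$ is imposed, so $\kappa(p)$ is the exact exponential rate for each fixed $p$ near $p_c$. In particular, the two lines of \eqref{eq:H} are of order
\[
\frac{n^{-1/2}}{1+|p-p_c|^2n}\,e^{-\zeta(p)n}\qquad\text{and}\qquad\Bigl(\frac1r+|p-p_c|\Bigr)e^{-\kappa(p)r}.
\]
On a regular tree, a supercritical cluster conditioned to be finite is exactly a subcritical cluster. For the volume, this duality survives to first order, uniformly over all cluster sizes.

\begin{corollary}
For $p$ slightly above $p_c$, define $p^*<p_c$ by $\zeta(p^*)=\zeta(p)$. As $p\downarrow p_c$ we have $p_c-p^*\sim p-p_c$ and
\[
\sup_{n\ge1}\left|\frac{\bP_p(|K_v|=n)}{\bP_{p^*}(|K_v|=n)}-1\right|\to0.
\]
\end{corollary}

This follows from Theorem \ref{thm:volume} for large $n$ and from continuity for bounded $n$.

Our proofs do not use \cite{OA}, but that result makes the theorems valid on every nonamenable quasi-transitive graph. Theorem \ref{thm:volume} fails on amenable graphs, where the supercritical decay is subexponential \cite{HH}. Some restriction on $p$ is also necessary.

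\begin{prop}\label{prop:example}
On the standard Cayley graph of $\Z^2*(\Z/2\Z)$, for every $p<1$ close enough to $1$, there are no constants $A>0$ and $b,\zeta\in\mathbb R$ with $\bP_p(|K_v|=n)\sim An^{-b}e^{-\zeta n}$.
\end{prop}

Two further results are close to ours. Hara and Slade \cite{HS00} proved the $n^{-3/2}$ law at $p=p_c$ on $\Z^d$ for large $d$, using the lace expansion. Hutchcroft \cite{H22b} estimated the growth of \emph{infinite} slightly supercritical clusters up to constants, with the exact exponential rate. We do not obtain exact asymptotics for the extrinsic radius, which is also treated in \cite{H22}.

\subsection{About the proofs and organization}

The proof of \eqref{eq:H} uses differential inequalities. We use exact equations instead, and take from \cite{H22} only the critical and subcritical estimates \eqref{eq:inputs}.
\begin{enumerate}
\item In Section \ref{sec:hulls} we prove exponential moment bounds for the union of the open paths joining a finite set to itself. The bounds are uniform in the presence of a large obstacle, provided that it is \emph{saturated}. Saturation is similar in spirit to the islands of Vir\'ag \cite{Vi}.
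\item In Section \ref{sec:system} we derive a quadratic equation in a Banach space by removing one branch of a cluster at a time. It is modelled on the Kirkwood--Salsburg equations \cite{GK}, and begins with the conditioning used in \cite{AN,HS90}. We have no small parameter, but large configurations contribute little, and this reduces the equation to finitely many unknowns. Infinite systems of generating functions have been analysed in a related way for random walks \cite{La}.
\item In Section \ref{sec:linear} we show that the linearised equations have a one-dimensional space of stationary solutions.
\item In Section \ref{sec:completing} we deduce Theorem \ref{thm:volume} by singularity analysis \cite{FS}, and Theorem \ref{thm:radius} from a scalar recursion like the one behind Kolmogorov's estimate for branching processes. Proposition \ref{prop:example} is proved in Section \ref{sec:away}.
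\end{enumerate}

\section{Hulls and saturated sets}\label{sec:hulls}

Until Section \ref{sec:away}, $G$ satisfies the hypotheses of Theorem \ref{thm:volume} and has maximum degree $\Delta$. Then $0<p_c<1$ and, as recorded in \cite[Section 1.1]{H22},
\begin{equation}\label{eq:inputs}
\bP_{p_c}(|K_v|\ge n)\asymp n^{-1/2},\qquad \bP_{p_c}(\Rad(K_v)\ge r)\asymp r^{-1},\qquad \bE_p|K_v|\asymp(p_c-p)^{-1},
\end{equation}
the last as $p\uparrow p_c$. All paths are self-avoiding, and matrix norms are operator norms on $L^2(V)$. We write $E[S]$ for the set of edges with both endpoints in $S$, and $\partial S$ for the outer vertex boundary. The set of vertices joined to $X$ by open paths avoiding $A$ is $K_X^A$, and $K_X=K_X^\varnothing$. See \cite{Gr} for the Harris and BK inequalities.

\subsection{Saturated sets}

Let $Q_{\ell,p}(x,y)$ be the $\bP_p$-probability that some open path of length $\ell$ joins $x$ to $y$. The following is a variant of \cite[Proposition 3.2]{H20}.

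\begin{lemma}
There exist $p_1>p_c$ and $a>0$ such that $\sum_{\ell\ge0}e^{2a\ell}\|Q_{\ell,p_1}\|<\infty$.
\end{lemma}

\begin{proof}
By BK, $\|Q_{\ell,p}\|$ is submultiplicative in $\ell$. By thinning, $Q_{\ell,p}\le(p/p_c)^\ell Q_{\ell,p_c}$ for $p\ge p_c$. It therefore suffices to show that $\|Q_{\ell,p_c}\|\to0$. Choose $s\in(0,1)$ with $q=p_c^s<p_{2\to2}$. For increasing events, $\log\bP_p(\cdot)/\log p$ is non-increasing in $p$ \cite[Theorem 2.38]{Gr}, so $T_{p_c}(x,y)^s\le T_q(x,y)$. Hence
$\|Q_{\ell,p_c}\|\le\sup_x\bP_{p_c}(|K_x|>\ell)^{1-s}\|T_q\|\to0$.
\end{proof}

Put $Q_\ell=Q_{\ell,p_1}$ and $U_i=(\sum_\ell e^{ia\ell}Q_\ell)^2$ for $i=1,2$. Given a threshold $\Gamma>\|U_2\|$, call a finite set $S$ \textbf{saturated} if $U_2\one_S(y)\le\Gamma$ for every $y\notin S$. The empty set is saturated. If $S$ is saturated and $y\notin S$, separating the terms of total length at most $n$ gives $U_1\one_S(y)\le C_n+e^{-an}\Gamma$ for every $n$. Thus there is $b=b(\Gamma)$, with $b=o(\Gamma)$ as $\Gamma\to\infty$, such that
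\begin{equation}\label{eq:ear}
\sum_{j=0}^\ell\langle Q_j\one_H,Q_{\ell-j}\one_{H\cup S}\rangle\le e^{-a\ell}\langle\one_H,U_1\one_{H\cup S}\rangle\le be^{-a\ell}|H|
\end{equation}
whenever $S$ is saturated and $H\subseteq V\setminus S$ is finite.

We measure finite sets by
\[
\rho(S)=|S|-\frac{\langle\one_S,U_2\one_S\rangle}{2\|U_2\|}\in\bigl[\tfrac12|S|,|S|\bigr].
\]
Adding a vertex $y$ increases $\rho$ by at most $1-U_2\one_S(y)/\|U_2\|$. Starting from any finite $S$, repeatedly add a vertex that violates saturation. Since $\rho\ge0$, this stops at a saturated set $\bar S$, and
\begin{equation}\label{eq:gain}
\rho(\bar S)\le\rho(S)-\bigl(\Gamma/\|U_2\|-1\bigr)|\bar S\setminus S|.
\end{equation}

\subsection{Exponential moments for hulls}

The \textbf{hull} $\Hull(D)$ of a finite set $D$ consists of $D$ and the vertices of all open paths with both endpoints in $D$. For finite $S$, let $\sN_S=\{\Hull(S)=S\}$. This event is decreasing and does not depend on $E[S]$. Put
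\[
n_p(S)=\bP_p(\sN_S),\qquad n(S)=n_{p_c}(S)\ge(1-p_c)^{\Delta|S|}.
\]
The \textbf{branch} of $S$ at $x\in S$ is $K_x^{S\setminus\{x\}}$. On $\sN_S$ the branches are disjoint.

If $\Hull(D)=B$ is finite then $\sN_B$ holds. Indeed, for $u\notin B$, Menger's theorem gives a vertex $c\ne u$ such that $K_u^{\{c\}}$ misses $D$. An open path can enter or leave $K_u^{\{c\}}$ only through $c$, so it cannot visit this set if both its endpoints are outside. Hence the set misses $B$, and then also $\Hull(B)$.

For disjoint finite $S$ and $Y$, let $\Hull_S(Y)$ consist of $Y$ and the interiors of all open paths from $Y$ to $Y\cup S$ whose interior avoids $S$. It is increasing in $\omega$ and in $Y$, and does not depend on $E[S\cup Y]$. On $\sN_S$ it equals $\Hull(S\cup Y)\setminus S$.

\begin{lemma}\label{lem:one}
There is $\Lambda=\Lambda(\Gamma)=o(\Gamma)$ such that
\[
\bE_p\exp\bigl(s|\Hull_S(Y)|\bigr)\le\exp(\Lambda s|Y|)
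\]
for all $p\le p_1$, $0\le s\le1/\Lambda$, saturated $S$ and finite $Y\subseteq V\setminus S$.
\end{lemma}

\begin{proof}
Let $Y\subseteq H\subseteq V\setminus S$. An \emph{ear of $H$ through $y$} is the trivial path if $y\in H$. Otherwise it is a path from $H$ to $H\cup S$ whose interior contains $y$ and avoids $H\cup S$. Every $y\in\Hull_S(Y)$ lies on an open ear of $H$.

Fix an enumeration of all finite paths. Given $y_1,\dots,y_k$, start with $H_0=Y$. At step $i$, choose the first open ear of $H_{i-1}$ through $y_i$, if there is one, and add its interior to form $H_i$. Let $\ell_i$ be its length.

Specifying the first $i-1$ ears means requiring their edges to be open and imposing a decreasing event on the other edges. No ear of $H_{i-1}$ uses an edge of these ears. By Harris, BK and \eqref{eq:ear}, the conditional probability that $\ell_i=\ell$, summed over $y_i$, is therefore at most $be^{-a\ell}|H_{i-1}|$. Writing $\ell=\sum_i\ell_i$ and using $x^k\le k!(2/a)^ke^{ax/2}$, we obtain
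\[
\bE_p|\Hull_S(Y)|^k\le b^k\sum_{\ell_1,\dots,\ell_k\ge0}e^{-a\ell}(|Y|+\ell)^k\le k!\,(Cb)^ke^{a|Y|/2},
\]
where $C$ depends only on $a$. For $s_0=1/(2Cb)$ and $Y\ne\varnothing$, the exponential moment of order $s_0$ is thus at most $2e^{a|Y|/2}\le e^{(1+a)|Y|}$. Jensen's inequality gives the claim with $\Lambda=(1+a)/s_0$.
\end{proof}

We now fix $\Gamma$ so large that
\begin{equation}\label{eq:Gamma}
\Gamma/\|U_2\|\ge5+4\Delta\Lambda.
\end{equation}
The next lemma controls the intersections of two independent configurations $\omega_1,\omega_2$. Given an integer $R$, call a finite set $J$ \textbf{sparse} if its points are at pairwise distance more than $2R$, and let $J^+$ be its $2R$-neighbourhood. For $S$ saturated and $L$ finite, let $\widetilde K$ be the set of last vertices of $\omega_2$-open paths that start in $L\setminus S$ and avoid $S$ except possibly at their last vertex. Put $I=\widetilde K\cap K_{S\cup L}(\omega_1)$.

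\begin{lemma}\label{lem:two}
There exist $R$, $C$ and $0<t\le\min(1,a)/\Lambda$ such that, for all $p\le p_1$, saturated $S$ and finite $L$,
\[
\sum_{J\text{ sparse}}2^{|J|}\,\bE_p\Bigl[\one(J\subseteq I)\,e^{t|\Hull_S((L\cup J^+)\setminus S;\,\omega_1)|+t|\Hull(L\cup J^+;\,\omega_2)|}\Bigr]\le Ce^{C|L|}.
\]
\end{lemma}

\begin{proof}
Order $J$ as $y_1,\dots,y_k$ and put $H_0=L\setminus S$. At step $i$ choose the first pair consisting of
\begin{itemize}
\item an $\omega_1$-open path from $y_i$ that ends on its first visit to $H_{i-1}\cup S$, and
\item an $\omega_2$-open path from $y_i$ that ends on its first visit to $H_{i-1}$ and avoids $S\setminus\{y_i\}$.
\end{itemize}
Such a pair exists if $y_i\in I$. Add its vertices outside $S$ to form $H_i$, and let $\ell_i$ be its total length. Since the $y_i$ are distinct, neither path can use an edge chosen earlier in the same configuration. As before, \eqref{eq:ear} bounds the conditional probability that $\ell_i=\ell$, summed over $y_i$, by $be^{-a\ell}|H_{i-1}|$.

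The union of the chosen paths connects each $y_i$ to $L$. The balls of radius $R$ about the $y_i$ are disjoint, and at most $|L|$ of them meet $L$. Hence $\ell=\sum_i\ell_i\ge R(k-|L|)$.

Both hulls in the statement increase if we add $H_k$ to $L\cup J^+$, and they then do not depend on the chosen edges. By Harris and Lemma \ref{lem:one}, the sets of size $k$ contribute at most
\[
\frac{(2b)^k}{k!}\sum_{\ell_1,\dots,\ell_k}\one\bigl(\ell\ge R(k-|L|)\bigr)\,e^{-a\ell}(|L|+\ell)^k\,e^{2\Lambda t(|L|+\ell+k\Delta^{2R+1})}.
\]
Bound the indicator by $e^{a(\ell-Rk+R|L|)/4}$, use $x^k\le k!(4/a)^ke^{ax/4}$, and choose $t$ by $2\Lambda t=\min(a/4,\Delta^{-2R-1})$. The display is then at most $e^{a(R+2)|L|/4}(C'be^{-aR/4})^k$, with $C'$ depending only on $a$. This is summable in $k$ when $R$ is large.
\end{proof}

Fix these $R$ and $t$, and put $\eta=t/5$. Conditioning on the first open path from $x$ to $y$ and applying Lemma \ref{lem:one} to its vertex set gives
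\begin{equation}\label{eq:That}
\widehat T(x,y):=\bE_{p_c}\bigl[\one(x\leftrightarrow y)e^{t|\Hull(\{x,y\})|}\bigr]\le\sum_\ell e^{a(\ell+1)}Q_\ell(x,y),\qquad\text{so }\|\widehat T\|<\infty.
\end{equation}

\begin{lemma}\label{lem:zero}
All the functions $n_p(S)$ extend holomorphically to a common complex neighbourhood of $p_c$, on which $|n_p(S)|\le n(S)e^{\eta|S|/4}$.
\end{lemma}

\begin{proof}
First restrict percolation to a finite set of edges. Then $n_p(S)=\sum_F(p-p_c)^{|F|}\bE_{p_c}[\nabla_F\one(\sN_S)]$, where $\nabla_F$ is the iterated discrete derivative in the edges of $F$. This derivative is bounded by $2^{|F|}$ and does not depend on the states of these edges. It vanishes unless every edge of $F$ lies on a path of $\omega\cup F$ with endpoints in $S$. Therefore
\[
|n_p(S)|\le\sum_F\Bigl(\frac{2|p-p_c|}{p_c}\Bigr)^{|F|}\bP_{p_c}\bigl(F\subseteq E[\Hull(S)]\bigr)\le\bE_{p_c}e^{2\Delta|p-p_c||\Hull(S)|/p_c}\le e^{|S|}
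\]
on a fixed small disc about $p_c$, by Lemma \ref{lem:one}. Vitali's theorem removes the restriction on the edges.

The subharmonic function $\log|n_p(S)/n(S)|$ is at most $C|S|$ on the disc. It is at most $0$ on the radius $p\ge p_c$, because $\sN_S$ is decreasing. It is thus bounded by $C|S|$ times the harmonic measure of the circle in the slit disc, which tends to $0$ as $p\to p_c$.
\end{proof}

\section{Setting up the main equations}\label{sec:system}

\subsection{States}

We treat the volume and the radius together. Let $h\in[0,1)$ and $r\in\Z\cup\{\infty\}$, and colour each vertex green independently with probability $h$. Let $A$ and $X$ be disjoint, with $X$ finite, and let $d:X\to\{0,1,\dots\}$ be a family of \textbf{delays}. We call $(A,X,d)$ \textbf{white} if $K_X^A$ is finite, contains no green vertex, and
\begin{equation}\label{eq:delay}
d'(y):=\min_{x\in X}\bigl(d(x)+\dist^A(x,y)\bigr)<r\qquad\text{for every }y\in K_X^A.
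\end{equation}
Here $\dist^A$ is the distance along open paths avoiding $A$. Let $Z(A,X,d)$ be the probability of this event.

A \textbf{state} is a triple $(S,X,d)$ with $S$ finite and $X\subseteq S$. Our unknowns are
\[
W_{p,h,r}(S,X,d)=\bP\bigl(\sN_S\text{ holds and }(S\setminus\{x\},\{x\},d(x))\text{ is white for every }x\in X\bigr).
\]
Thus the branch at each $x\in X$ must be white with delay $d(x)$. We have $W_{p,h,r}(S,\varnothing)=n_p(S)$, and $W_*:=W_{p_c,0,\infty}$ equals $n(S)$ for all $X$ and $d$. For complex automorphism-invariant functions on states, define
\[
\|W\|_i=\sup_{(S,X,d)}\frac{|W(S,X,d)|}{w_i(S,X,d)},\qquad w_i(S,X,d)=n(S)\,e^{\eta(\rho(S)+|X|+i\max d)},\qquad i=0,1,
\]
with $\max d=0$ if $X=\varnothing$. We work in the Banach space defined by $\|\cdot\|_0$. The weaker norm $\|\cdot\|_1$ will show that long delays have little influence. From now on $p$ is close to $p_c$, and Lemma \ref{lem:zero} gives
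\begin{equation}\label{eq:apriori}
0\le W_{p,h,r}(S,X,d)\le e^{-\eta|S|/4}w_0(S,X,d).
\end{equation}

A \textbf{pattern} $\sigma$ for a finite set $D$ is a possible finite value $B$ of $\Hull(D)$, together with the states of the edges in $E[B]$. A pattern \emph{relative to} $S\subseteq D$ omits the edges of $E[S]$. Let $\pi_p(\sigma)$ be the product of the factors $p$ and $1-p$ of the specified edges. The pattern occurs exactly when these edges have the specified states and $\sN_B$ holds, so $\bP_p(\sigma)=\pi_p(\sigma)n_p(B)$.

Suppose $A\cup X\subseteq D$. Then $K_X^A$ is the union of the branches of $B$ at the points of $X'=K_X^A\cap B$. The pattern determines both $X'$ and the delays $d'$ on $X'$ given by \eqref{eq:delay}. Since hulls are almost surely finite,
\begin{equation}\label{eq:Z}
Z(A,X,d)=\sum_\sigma\pi_p(\sigma)\,W_{p,h,r}(B,X',d').
\end{equation}
We bound all such sums in the same way. A pattern relative to $S$ specifies at most $\Delta|B\setminus S|$ edges, so $|\pi_p(\sigma)|\le e^{\eta|B\setminus S|}\pi_{p_c}(\sigma)$ for complex $p$ near $p_c$. If $|X'|-|X|$ and $\max d'-\max d$ are at most $|B\setminus S|$, it follows that
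\begin{equation}\label{eq:book}
|\pi_p(\sigma)W(B,X',d')|\le\|W\|_i\,\bP_{p_c}(\sigma)\,e^{\eta(\rho(B)+|X|+i\max d+3|B\setminus S|)}.
\end{equation}
Recall also that $\rho(B)\le\rho(S)+|B\setminus S|$. Taking $S=\varnothing$ and using Lemma \ref{lem:one}, we see that \eqref{eq:Z} is a $\|\cdot\|_1$-bounded linear functional of $W$, holomorphic in $p$. Since $t=5\eta$, a factor $e^{\eta|B|}$ is left to spare.

\subsection{Removing one branch}

Write $f(A,x,j)=1-Z(A,\{x\},j)$. We consider two situations.
\begin{itemize}
\item[(I)] $(S,X,d)$ is a state and $x\in X$. Let $\sE$ be the event defining $W(S,X\setminus\{x\},d)$, let $\sE_0=\sN_S$, and let $\cC$ be the union of the branches of $S$ at points other than $x$.
\item[(II)] $A$, $X$ and $\{x\}$ are disjoint finite sets, and $d\equiv0$. Let $\sE_0=\{x\notin K_X^A\}$, let $\sE=\sE_0\cap\{(A,X,0)\text{ is white}\}$, and let $\cC=A\cup K_X^A$.
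\end{itemize}
In both cases, conditioning on $\cC$, its colours and its incident edges gives
\begin{equation}\label{eq:cond}
\bP\bigl(\sE,\ (\cC,\{x\},d(x))\text{ is not white}\bigr)=\bE\bigl[\one(\sE)f(\cC,x,d(x))\bigr].
\end{equation}
In case (I) the left side is $W_{p,h,r}(S,X\setminus\{x\},d)-W_{p,h,r}(S,X,d)$.

Given $N$, call a state with $X\ne\varnothing$ \textbf{small} if $\operatorname{diam}S\le N$ and $\max d-\min d\le N$, and \textbf{large} otherwise.

\begin{prop}\label{prop:bilinear}
In both situations, \eqref{eq:cond} equals $\mathsf B_p(W_{p,h,r},W_{p,h,r})$ for a bilinear form $\mathsf B_p$ that is holomorphic in $p$ and satisfies
\[
|\mathsf B_p(W,W')|\le C\|W\|_i\|W'\|_j\qquad(i,j\in\{0,1\},\ i+j\le1).
\]
It has the following further properties.
\begin{enumerate}
\item[(a)] $\mathsf B_p(\,\cdot\,,W_*)=0$.
\item[(b)] $\mathsf B_{p_c}(W_*,W')=\bE_{p_c}[\one(\sE_0)\mathsf f_{\cC,p_c}(W')]$. Here, for each finite value of $\cC$, $\mathsf f_{\cC,p}$ is a $\|\cdot\|_1$-bounded linear functional, holomorphic in $p$, with $\mathsf f_{\cC,p}(W_{p,h,r})=f(\cC,x,d(x))$.
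\item[(c)] In case \textup{(I)} with $S$ saturated, one can take $C=C_0w_{i+j}(S,X,d)$ with $C_0$ independent of the state. If $W'$ is supported on large states, $C_0$ can be replaced by a constant tending to $0$ as $N\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
In the setting of (c), let $S_0=S$ and let $L$ consist of $x$ and its neighbours. Otherwise let $S_0=\varnothing$, and also put $S$ or $A\cup X$ into $L$. In every case $S_0$ is saturated, and on $\sE_0$ the event $\sN_{S_0}$ holds and
\[
S_0\setminus\{x\}\subseteq\cC\subseteq K_{S_0\cup L}\setminus\{x\}.
\]
Evaluate $\sE$ and $\cC$ in a coloured configuration $\omega_1$, and compute $f$ using an independent one, $\omega_2$. Define $\widetilde K$ and $I$ as in Lemma \ref{lem:two}, with $S_0$ in place of $S$. By that lemma $I$ is almost surely finite.

The first vertex of $\cC$ on any $\omega_2$-open path from $x$ lies in $L\cup\widetilde K$. Hence $f(\cC,x,d(x))$ is the $\omega_2$-expectation of $g(\cC\cap\widetilde K)$, where $g(F)$ is the indicator that $((\cC\cap L)\cup F,\{x\},d(x))$ is not white.

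Ordinary inclusion--exclusion would have too many terms, so we group them by a partition scheme in the manner of Penrose \cite{Pe}. Order $V$, and write $g(F)=\sum_{F'\subseteq F}\hat g(F')$ for finite $F$. Assign a sparse set $J$ to each $F'$ by repeatedly selecting its largest remaining point and deleting the ball of radius $2R$ about that point. The sets assigned to $J$ are exactly those with $J\subseteq F'\subseteq J^\circ$, where $J^\circ\subseteq J^+$ consists of the vertices $u$ that are within distance $2R$ of some $y\in J$ with $u\le y$. Therefore
\[
g(F)=\sum_{J\subseteq F\text{ sparse}}\ \sum_{J'\subseteq J}(-1)^{|J'|}g\bigl((F\cap J^\circ)\setminus J'\bigr).
\]

Apply this with $F=\cC\cap\widetilde K\subseteq I$. For each $J$, condition on the pattern $\sigma_1$ of $S_0\cup L\cup J^+$ in $\omega_1$, relative to $S_0$, and on the pattern $\sigma_2$ of $L\cup J^+$ in $\omega_2$. These determine $\sE_0$, $\cC\cap(L\cup J^+)$ and $\widetilde K\cap J^+$. As in \eqref{eq:Z}, each whiteness requirement becomes a requirement on branches of the corresponding hull $B_1$ or $B_2$. This leads to
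\begin{multline}\label{eq:B}
\mathsf B_p(W,W')=\sum_{J}\sum_{\sigma_1,\sigma_2}\pi_p(\sigma_1)\pi_p(\sigma_2)\,\one(\sE_0,\ J\subseteq\cC\cap\widetilde K)\,W(B_1,X_1,d_1)\\
\times\sum_{J'\subseteq J}(-1)^{|J'|}\bigl[W'(B_2,\varnothing)-W'(B_2,X_{J'},d_{J'})\bigr].
\end{multline}
By \eqref{eq:book}, the sum of the absolute values of the terms is at most a constant times
\[
\|W\|_i\|W'\|_j\,e^{\eta(\rho(S_0)+|X|+(i+j)\max d)}\sum_J2^{|J|}\bE_{p_c}\Bigl[\one\bigl(\omega_1\in\sN_{S_0},\,J\subseteq I\bigr)e^{4\eta(|B_1\setminus S_0|+|B_2|)}\Bigr].
\]
On $\sN_{S_0}$ the sets $B_1\setminus S_0$ and $B_2$ are the hulls in Lemma \ref{lem:two}. The integrand in that lemma is increasing and $\sN_{S_0}$ is decreasing. By Harris, the last sum is at most $Ce^{C|L|}n(S_0)$, even with $5\eta$ in place of $4\eta$. This justifies the rearrangements and proves the norm bounds and holomorphy.

In the setting of (c), $B_2$ has diameter at most $4|B_2|+4R+2$, and the delays $d_{J'}$ differ by at most $|B_2|$. A large state therefore requires $4|B_2|\ge N-4R-2$, and the spare factor $e^{\eta|B_2|}$ finishes the proof of (c). Property (a) is visible in \eqref{eq:B}. For (b), note that $\pi_{p_c}(\sigma_1)W_*(B_1,X_1,d_1)=\bP_{p_c}(\sigma_1)$, and let $\mathsf f_{\cC,p}$ be the sum over $J\subseteq\cC$, $\sigma_2$ and $J'$ with $\cC$ held fixed.
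\end{proof}

\subsection{Reduction to finitely many unknowns}

We now write one equation for each state with $X\ne\varnothing$. If $S$ is saturated, we choose $x\in X$ and use
\[
W(S,X,d)=W(S,X\setminus\{x\},d)-\mathsf B_p(W,W).
\]
If not, we condition on the pattern of $\bar S$ relative to $S$ and use
\[
W(S,X,d)=\sum_\sigma\pi_p(\sigma)\one(\sN_S)W(B,X',d').
\]
Here $X'$ consists of the points of $B$ in the branches of $S$ at $X$, with the delays inherited along these branches. All choices are made once for each class of states under automorphisms and the shift $d\mapsto d+1$. We abbreviate the resulting system, which $W_{p,h,r}$ satisfies, as
\begin{equation}\label{eq:system}
W=\mathcal A_pW-\mathcal B_p(W,W).
\end{equation}

\begin{lemma}\label{lem:contract}
The operator $\mathcal A_p$ has norm at most $e^{-\eta}$ for both $\|\cdot\|_0$ and $\|\cdot\|_1$.
\end{lemma}

\begin{proof}
For saturated $S$, removing $x$ from $X$ reduces $w_i$ by a factor of at least $e^\eta$. Otherwise put $j=|\bar S\setminus S|\ge1$ and $Y=\partial(\bar S\setminus S)\setminus\bar S$. On $\sN_S$ we have $B\setminus\bar S\subseteq\Hull_{\bar S}(Y)$. By \eqref{eq:book}, \eqref{eq:gain} and Harris,
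\[
\frac{|\mathcal A_pW(S,X,d)|}{w_i(S,X,d)}\le\|W\|_i\,e^{\eta j(4-\Gamma/\|U_2\|)}\,\bE_{p_c}e^{4\eta|\Hull_{\bar S}(Y)|}.
\]
Since $|Y|\le\Delta j$, Lemma \ref{lem:one} and \eqref{eq:Gamma} bound this by $e^{-\eta j}\|W\|_i$.
\end{proof}

The maps $\mathcal A_p$ and $\mathcal B_p$ are holomorphic in $p$, being uniformly bounded with holomorphic coordinates. Regard the right side of \eqref{eq:system} as a function of the values of $W$ on large states. By Proposition \ref{prop:bilinear}(a), its derivative is
\[
\mathcal A_p-\mathcal B_p(\,\cdot\,,W-W_*)-\mathcal B_p(W,\,\cdot\,).
\]
By Lemma \ref{lem:contract} and Proposition \ref{prop:bilinear}(c), we can fix $N$ so that this has norm at most $e^{-\eta/2}$, for both norms, whenever $|p-p_c|$ and $\|W-W_*\|_0$ are small.

Up to automorphism there are finitely many small states with $\min d=0$, say $k$ of them. Let $y_{p,h,r}\in[0,1]^k$ list the values of $W_{p,h,r}$ on these, and let $y_*=y_{p_c,0,\infty}$. We identify a function on all small states with a sequence $Y=(Y_j)_{j\ge0}$ in $\mathbb C^k$, where $j=\min d$. Our norms are equivalent to $\sup_j|Y_j|$ and $\sup_je^{-\eta j}|Y_j|$, where $|\cdot|$ is the maximum norm. The constant sequence with value $y$ is written $\bar y$.

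The sequence associated with $W_{p,h,r}$ is $(y_{p,h,r-j})_j$. Its terms with $j$ near $r$ are not close to $y_*$, so we truncate. Let $\widetilde W_{p,h,r}$ equal $W_{p,h,r}$ on states with $\max d\le r/2$, and $W_{p,h,\infty}$ on the others. Let $Y_{p,h,r}$ be its restriction to small states.

\begin{prop}\label{prop:reduce}
As $(p,h,r)\to(p_c,0,\infty)$ we have $\|Y_{p,h,r}-\bar y_*\|_0\to0$. There is a holomorphic map $\cW(p,Y)$, defined in a $\|\cdot\|_0$-neighbourhood of $(p_c,\bar y_*)$ and uniformly Lipschitz in $Y$ for $\|\cdot\|_1$, such that
\[
\|W_{p,h,r}-\cW(p,Y_{p,h,r})\|_1=O(e^{-\eta r/2}).
\]
It equals $Y$ on small states and $n_p(S)$ when $X=\varnothing$. If $Y$ is constant, $\cW(p,Y)$ is invariant under $d\mapsto d+1$.
\end{prop}

\begin{proof}
We first show that $\|\widetilde W_{p,h,r}-W_*\|_0\to0$. By \eqref{eq:apriori} we need only consider sets $S$ of bounded size. For these, $n(S)$ is bounded below, and $n_p(S)\to n(S)$ uniformly by Lemma \ref{lem:zero}. Also $\widetilde W_{p,h,r}$ differs from $n_p(S)$ by at most
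\[
|S|\sup_x\bP\bigl(|K_x|\ge r/2\text{ or }K_x\text{ contains a green vertex}\bigr),
\]
which tends to $0$ because critical clusters are finite.

Prescribe the values on states that are not large as in the statement. The implicit function theorem gives a unique solution $\cW(p,Y)$ near $W_*$ of the equations \eqref{eq:system} at large states. Uniqueness gives the shift invariance, and contraction for $\|\cdot\|_1$ gives the Lipschitz bound. Finally, $\|W_{p,h,r}-\widetilde W_{p,h,r}\|_1=O(e^{-\eta r/2})$, and both functions are bounded in $\|\cdot\|_0$. So $\widetilde W_{p,h,r}$ satisfies \eqref{eq:system} up to an error $O(e^{-\eta r/2})$ in $\|\cdot\|_1$. Contraction for $\|\cdot\|_1$ then gives the stated estimate.
\end{proof}

\section{Analysis of the linearised equations}\label{sec:linear}

Call a scalar function $g(p,h,Y)$ \textbf{admissible} if it is holomorphic near $*=(p_c,0,\bar y_*)$, real for real arguments, and uniformly Lipschitz in $Y$ for $\|\cdot\|_1$. By Cauchy's estimates, on a smaller neighbourhood,
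\begin{equation}\label{eq:fading}
\text{every partial derivative of $g$ of fixed order that involves $Y_j$ is $O(e^{-\eta j})$.}
\end{equation}
We say that $g$ \textbf{represents} a quantity $F(p,h,r)$ if $F=g(p,h,Y_{p,h,r})+O(e^{-\eta r/2})$ near $(p_c,0,\infty)$, with equality when $r=\infty$. By Proposition \ref{prop:reduce}, each linear or bilinear expression in Section \ref{sec:system} is represented by its composition with $\cW$. A \textbf{relation} is an admissible function that represents $0$.

A \textbf{tangent vector} is a pair $(\dot h,\dot y)\in\mathbb R\times\mathbb R^k$ such that $Dg(*)(0,\dot h,\bar{\dot y})=0$ for every relation $g$. Given a tangent vector, we set $\partial F=Dg(*)(0,\dot h,\bar{\dot y})$ whenever $g$ represents $F$. This does not depend on the choice of $g$, so any identity between represented quantities may be differentiated.

\begin{prop}\label{prop:line}
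The tangent vectors form a line, spanned by a vector $(0,-\be)$. For every $v\in V$, the coordinate $\be_v$ of $\be$ at the state $(\{v\},\{v\},0)$ is positive.
\end{prop}

Fix a tangent vector, on which constants may now depend. Put $\dot W=D_Y\cW(p_c,\bar y_*)\bar{\dot y}$ and $\phi(A,X)=-\partial Z(A,X,0)$, and write $\phi(A,x)$ when $X=\{x\}$. The function $\dot W$ is shift invariant, so \eqref{eq:Z} gives $\partial f(A,x,j)=\phi(A,x)$ for every $j$. Differentiate \eqref{eq:cond} in case (I), using Proposition \ref{prop:bilinear}(a) and (b). Since $\dot W(S,\varnothing)=0$, we obtain
\begin{equation}\label{eq:additive}
\dot W(S,X,d)=-\sum_{x\in X}\nu(S,x),\qquad\text{where }\nu(S,x)=\bE_{p_c}\bigl[\one(\sN_S)\phi(\cC,x)\bigr].
\end{equation}
As $\|\dot W\|_0<\infty$, we have $|\nu(S,x)|\le Cn(S)e^{\eta|S|}$.

For finite $D$, define a finite signed measure $\mu_D$ on pairs $(\sigma,u)$, where $\sigma$ is a pattern for $D$ and $u\in B$, by giving such a pair mass $\pi_{p_c}(\sigma)\nu(B,u)$. By \eqref{eq:Z} and \eqref{eq:additive},
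\begin{equation}\label{eq:mu}
-\partial Z(A,X,d)=\phi(A,X)=\mu_D(u\in K_X^A)\qquad\text{for all $d$ and all }D\supseteq A\cup X.
\end{equation}

\begin{lemma}\label{lem:growth}
We have $|\phi(A,X)|\le C\bigl(|X|+\langle\one_X,\widehat T\one_A\rangle\bigr)$ for all disjoint finite sets $A,X$.
\end{lemma}

\begin{proof}
We first take $X=\{x\}$. For $y\in K_x\setminus\{x\}$, let $D_y$ be the set of vertices $u\in K_x$ such that every open path from $x$ to $u$ visits $y$. This is the branch of $\Hull(\{x,y\})$ at $y$. These sets are nested or disjoint. Let $\mathcal M$ be the set of $y\in K_x\setminus K_x^A$ such that every other vertex common to all open paths from $x$ to $y$ lies in $K_x^A$. The sets $D_y$ with $y\in\mathcal M$ partition $K_x\setminus K_x^A$, and the pattern of $\{x,y\}$ determines whether $y\in\mathcal M$.

For each $y\in\mathcal M$ there is $z\in A$ with $\Hull(\{x,y\})=\Hull(\{x,z\})$. To see this, take an open path from $x$ to $y$, and let $c$ be its last vertex before $y$ that lies on all such paths. Since $c\in K_x^A$ and $y\notin K_x^A$, the path visits some $z\in A$ after $c$. Clearly $z\in\Hull(\{x,y\})$. No vertex other than $y$ separates $y$ from $\{x,z\}$, so $y\in\Hull(\{x,z\})$ by Menger's theorem. The two hulls are therefore equal.

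Let $F$ be the expected number of $y\in\mathcal M$ whose branch $D_y$ is not white with delay $0$. We represent $F$ in two ways. Conditioning on the pattern of $A\cup\{x\}$, whose hull contains $\mathcal M$, gives
\[
\partial F=\mu_{A\cup\{x\}}(u\in K_x\setminus K_x^A)=\phi(\varnothing,x)-\phi(A,x).
\]
Conditioning instead on the pattern of $\{x,y\}$, for each $y$, gives
\[
F=\sum_y\sum_\sigma\pi_p(\sigma)\one(y\in\mathcal M)\bigl[W_{p,h,r}(B,\varnothing)-W_{p,h,r}(B,\{y\},0)\bigr].
\]
By the previous paragraph, this functional has norm at most
\[
C\sum_{z\in A}\bE_{p_c}\Bigl[\one(x\leftrightarrow z)\,|\Hull(\{x,z\})|\,e^{4\eta|\Hull(\{x,z\})|}\Bigr]\le C'\widehat T\one_A(x).
\]
Hence $|\phi(A,x)|\le C(1+\widehat T\one_A(x))$.

Now differentiate \eqref{eq:cond} in case (II). Conditioning on the pattern of $D=A\cup X\cup\{x\}$ shows that the left side has derivative $\mu_D(u\in K_x^A\setminus K_X^A)$. Thus
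\[
\phi(A,X\cup\{x\})-\phi(A,X)=\bE_{p_c}\bigl[\one(x\notin K_X^A)\,\phi(A\cup K_X^A,x)\bigr].
\]
This is at most $C(1+\widehat T\one_A(x)+\widehat TT_{p_c}\one_X(x))$ in absolute value. Add the points of $X$ one at a time, and use $\langle\one_X,\widehat TT_{p_c}\one_X\rangle\le C|X|$.
\end{proof}

For $q<p_c$ put $s_q=(p_c-q)/(1-q)$, and let $\psi(A,x)=\liminf_{q\uparrow p_c}s_q\bE_q|K_x^A|$. This function does not depend on the tangent vector.

\begin{lemma}\label{lem:harnack}
We have $\dot h=0$ and $|\phi(A,x)|\le C\psi(A,x)$. If the values $\phi(A,x)$ are non-negative and not all zero, then also $\phi(A,x)\ge c\psi(A,x)$ for some $c>0$.
\end{lemma}

\begin{proof}
Let $x\in X$, and let $O$ be the set of vertices outside $A\cup X$ joined to $x$ by an open edge. For $r\ge1$ we have $Z(A,X,0)=(1-h)\bE_pZ(A\cup\{x\},(X\setminus\{x\})\cup O,\one_O)$. Differentiating gives
\begin{equation}\label{eq:step}
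\phi(A,X)=\dot h+\bE_{p_c}\phi\bigl(A\cup\{x\},(X\setminus\{x\})\cup O\bigr).
\end{equation}
Couple percolation at $q$ and $p_c$ monotonically, and let $K$ be the set $K_x^A$ at parameter $q$. Starting from $(A,\{x\})$, apply \eqref{eq:step} to the vertices of $K$ in the order in which an exploration of $K$ finds them. Lemma \ref{lem:growth} bounds the resulting martingale by $C(|A|+|K|)$, so optional stopping gives
\begin{equation}\label{eq:sprinkle}
\phi(A,x)=\dot h\,\bE|K|+\bE\,\phi(A\cup K,X_q).
\end{equation}
Here $X_q$ is the set of vertices of $\partial K\setminus A$ joined to $K$ by a $p_c$-open edge. Given $K$, each vertex of $\partial K\setminus A$ lies in $X_q$ with probability between $s_q$ and $\Delta s_q$. By Lemma \ref{lem:growth} and \eqref{eq:That}, the last term of \eqref{eq:sprinkle} has absolute value at most $Cs_q(\bE|K|+|A|)$. Taking $A=\varnothing$, dividing by $\bE|K|$ and letting $q\uparrow p_c$ shows that $\dot h=0$. The upper bound follows.

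Suppose now that the values $\phi(A,x)$ are non-negative and not all zero. By \eqref{eq:additive} the measures $\mu_D$ are positive. By \eqref{eq:mu}, $\phi$ is then decreasing in $A$, and increasing and subadditive in $X$. For neighbours $x$ and $y$, \eqref{eq:step} gives $\phi(\varnothing,x)\ge p_c\phi(\varnothing,\{x,y\})\ge p_c\phi(\varnothing,y)$. By quasi-transitivity, $\inf_x\phi(\varnothing,x)>0$.

The quantity $\mu_D(u\in K_x\cap K_y)=\phi(\varnothing,x)+\phi(\varnothing,y)-\phi(\varnothing,\{x,y\})$ is the same for all $D\supseteq\{x,y\}$. Taking $D=\{x,y\}$ bounds it by $C\widehat T(x,y)$. So for finite $S$, the function $\#\{x\in S:u\in K_x\}$ has $\mu_S$-integral at least $c|S|$, and its square has integral at most $C|S|$. By Cauchy--Schwarz, $\phi(\varnothing,S)\ge c|S|$. (This is an analogue of the estimate in the proof of \cite[Proposition 3.1]{H22}, which is credited there to Godin.) Applying \eqref{eq:step} to every vertex of $S$ then gives $\phi(S,\partial S)\ge c|S|$.

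Take $S=A\cup K$. By \eqref{eq:mu} and subadditivity,
\[
\bE[\phi(S,X_q)\mid K]\ge s_q\,\phi(S,\partial K\setminus A)\ge s_q\bigl(\phi(S,\partial S)-C|A|\bigr)\ge s_q\bigl(c|K|-C|A|\bigr).
\]
Insert this into \eqref{eq:sprinkle} and let $q\uparrow p_c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:line}]
By \eqref{eq:additive} and Lemma \ref{lem:harnack}, a tangent vector is determined by the values $\phi(A,x)$. Normalise $(h,y_{p_c,h,\infty}-y_*)$ to have length one and take a subsequential limit as $h\downarrow0$. This is a non-zero tangent vector. Its function $\phi_0$ is non-negative, since $1-Z$ is non-negative and vanishes at $(p_c,0,\infty)$. Thus $\phi_0\asymp\psi$, and $\phi_0(\varnothing,v)>0$ for all $v$.

Let $\phi$ come from any tangent vector. Since $|\phi(A,x)|\le C\phi_0(A,x)$, there is a largest $\lambda$ such that $\phi(A,x)\ge\lambda\phi_0(A,x)$ for all $A$ and $x$. If $\phi-\lambda\phi_0$ were not zero, Lemma \ref{lem:harnack} would bound it below by a positive multiple of $\phi_0$, contradicting maximality.
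\end{proof}

\section{Completing the proofs}\label{sec:completing}

Fix a vertex $o$ and normalise $\be_o=1$. By Proposition \ref{prop:line} we can choose relations $\mathbf g=(g_1,\dots,g_k)$ whose differentials in $(\dot h,\dot y)$ form a basis of the annihilator of $(0,\be)$, and such that the differential of $g_1$ is $\dot h$. Put
\[
M_v(p,h)=1-\bE_p\bigl[(1-h)^{|K_v|}\one(|K_v|<\infty)\bigr],
\]
so that $1-M_v(p,h)$ is a coordinate of $y_{p,h,\infty}$. Apply the implicit function theorem to $\mathbf g(p,h,\bar y)=0$. It gives functions $\cH$ and $\mathbf y$, holomorphic near $(p_c,0)$ and real for real arguments, with $\mathbf g(p,\cH(p,m),\bar{\mathbf y}(p,m))=0$ and $\partial_m\mathbf y(p_c,0)=-\be$, such that
\begin{equation}\label{eq:state}
h=\cH\bigl(p,M_o(p,h)\bigr)\qquad\text{and}\qquad y_{p,h,\infty}=\mathbf y\bigl(p,M_o(p,h)\bigr)
\end{equation}
for $p$ near $p_c$ and small $h\ge0$.

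For $p<p_c$, \eqref{eq:state} and \eqref{eq:inputs} give $\cH(p,0)=0$ and $\partial_m\cH(p,0)=1/\bE_p|K_o|\asymp p_c-p$. Also $M_o(p_c,h)\asymp\sqrt h$ by \eqref{eq:inputs}. So there are constants $\alpha,\beta>0$ with
\begin{equation}\label{eq:normal}
\cH(p,m)=m\bigl[\beta m-\alpha(p-p_c)+O(|m|^2+|p-p_c|^2)\bigr].
\end{equation}

\subsection{The volume}

Let $\mathscr G_p(z)=\sum_n\bP_p(|K_v|=n)z^n$. Equation \eqref{eq:state} describes this function near $z=1$. The next lemma deals with the rest of the unit circle.

\begin{lemma}\label{lem:circle}
For each $\varrho>0$ there is $\eps>0$ such that $\mathscr G_p$ extends holomorphically to $\{|z|<1+\eps,\ |z-1|>\varrho\}$, and is bounded there uniformly for $p$ near $p_c$.
\end{lemma}

\begin{proof}
Fix a maximal independent set $\mathcal I$ with $v\notin\mathcal I$. Call a vertex of $\mathcal I$ \emph{thin} if at most one of its edges is open. Condition on the set of thin vertices and on all edges not incident to them. This determines the set $K^\circ$ of vertices of $K_v$ that are not thin. The thin neighbours $y$ of $K^\circ$ then belong to $K_v$ independently, with probabilities $q_y$ bounded away from $0$ and $1$. Thus, for $|z|<1$,
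\[
\mathscr G_p(z)=\bE_p\Bigl[\one(|K^\circ|<\infty)\,z^{|K^\circ|}\prod_y(1-q_y+q_yz)\Bigr].
\]
Since $|1-q+qz|^2=1-q+q|z|^2-q(1-q)|z-1|^2$, there is $c=c(\varrho)>0$ such that each factor of the product has modulus at most $e^{-c}$ in the stated region, for all small $\eps$.

Let $n_1$ be the number of vertices of $\mathcal I$ adjacent to $K_v\setminus\mathcal I$, and let $n_2$ be the number of these that are thin. The product has $n_2$ factors, and $|K_v|\le(\Delta+1)n_1$ by maximality of $\mathcal I$. Explore $K_v$, revealing all edges at a vertex of $\mathcal I$ as soon as one of them is queried. Each such vertex is thin with conditional probability at least $(1-p)^\Delta$. So $\bE_p[e^{-cn_2}\one(n_1=n)]\le e^{-c'n}$ for some $c'=c'(\varrho)>0$. The expectation above therefore converges uniformly in the region once $(\Delta+1)\eps<c'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
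By \eqref{eq:normal}, $\cH(p,\cdot)$ has a unique critical point near $0$, depending analytically on $p$. Define $\zeta(p)$ by letting $1-e^{\zeta(p)}$ be the critical value. Then $\zeta$ is analytic and
\[
\zeta(p)=\frac{\alpha^2}{4\beta}(p-p_c)^2+O(|p-p_c|^3).
\]
We can write $\cH(p,m)=1-e^{\zeta(p)}+u(p,m)^2$ with $u$ holomorphic and $\partial_mu(p_c,0)=\sqrt\beta$. For $h>0$, the quantity $u(p,M_o(p,h))$ is continuous, non-zero, and positive at $p=p_c$, so it is positive. Invert $u$ in the variable $m$ and use \eqref{eq:state}. For real $z$ slightly below $1$ this gives
\begin{equation}\label{eq:sqrt}
\mathscr G_p(z)=1-F_v\Bigl(p,\sqrt{e^{\zeta(p)}-z}\Bigr),
\end{equation}
where $F_v(p,u)$ is holomorphic near $(p_c,0)$, real for real arguments, and satisfies $\partial_uF_v(p_c,0)=\be_v/\sqrt\beta>0$.

Formula \eqref{eq:sqrt} continues $\mathscr G_p$ to a disc $|z-1|<2\varrho$ slit along $[e^{\zeta(p)},\infty)$, with $\varrho$ independent of $p$. Combining this with Lemma \ref{lem:circle}, we obtain a uniformly bounded continuation to $\{|z|<1+\eps\}\setminus[e^{\zeta(p)},\infty)$. Fix a small $s_0>0$. In Cauchy's formula, deform the contour to the circle of radius $e^{\zeta(p)+s_0}$ together with both sides of the slit. Substituting $z=e^{\zeta(p)+s}$ on the slit gives
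\[
e^{\zeta(p)n}\bP_p(|K_v|=n)=\frac1\pi\int_0^{s_0}\operatorname{Im}F_v\Bigl(p,i\sqrt{e^{\zeta(p)}(e^s-1)}\Bigr)e^{-ns}\,ds+O(e^{-s_0n}).
\]
Only the odd part of $F_v(p,\cdot)$ contributes. The right side is therefore $\int_0^{s_0}\sqrt s\sum_{j\ge0}a_j(p)s^je^{-ns}\,ds+O(e^{-s_0n})$, where the series is jointly analytic in $(p,s)$ and $a_0(p)=\pi^{-1}e^{\zeta(p)/2}\partial_uF_v(p,0)>0$. Truncating the series and integrating proves the theorem, with $A_{v,j}(p)=a_j(p)\int_0^\infty s^{j+1/2}e^{-s}ds$.
\end{proof}

\subsection{The radius}

Take $h=0$ and put $\xi_r=y_{p,0,\infty}-y_{p,0,r}\in[0,1]^k$ for $r\in\Z$. Each coordinate is non-increasing in $r$, and the coordinate at $(\{v\},\{v\},0)$ is $\bP_p(r\le\Rad(K_v)<\infty)$. Let $m_r$ be this coordinate for $v=o$. All limits below are as $(p,r)\to(p_c,\infty)$.

The $j$th term of $\bar y_{p,0,\infty}-Y_{p,0,r}$ lies between $0$ and $\xi_{r-j}$ coordinatewise. It equals $\xi_{r-j}$ for $j\le r/2-N$ and vanishes for $j>r/2$.

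\begin{lemma}\label{lem:direction}
There is $\eta'\in(0,\eta/8)$ such that $|\xi_{r-j}|\le e^{\eta'j}|\xi_r|$ for all $j\ge0$ whenever $(p,r)$ is close enough to $(p_c,\infty)$. Moreover $\xi_{r-j}/m_r\to\be$ for each fixed $j$.
\end{lemma}

\begin{proof}
Given a small state, condition on the pattern of $S\cup\partial S$. The branches of the resulting hull at points of $S$ are single vertices, which are white when $r$ is large. All other relevant branches have delay at least $1$. So $y_{p,0,r}$ is a $\|\cdot\|_1$-bounded linear function of $W_{p,0,r-1}$. By Proposition \ref{prop:reduce},
\begin{equation}\label{eq:forward}
y_{p,0,r}=\mathbf F(p,Y_{p,0,r-1})+O(e^{-\eta r/2})
\end{equation}
for some $\mathbf F$ with admissible coordinates, with equality for $r=\infty$. Let $P_j$ be the derivative of $\mathbf F$ in $Y_{j-1}$ at $(p_c,\bar y_*)$. The function $D(s)=\det(\mathrm{Id}-\sum_{j\ge1}P_js^j)$ is holomorphic for $|s|<e^\eta$, and $D(0)=1$. Choose $\eta'\in(0,\eta/8)$ so that $D$ has no zero with $1<|s|\le e^{\eta'}$.

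Call $r$ a \emph{record} for $p$ if $|\xi_{r-j}|\le e^{\eta'j}|\xi_r|$ for all $j\ge0$. Since $\xi_0=y_{p,0,\infty}$, a record satisfies $|\xi_r|\ge ce^{-\eta'r}$. Along any sequence of records with $(p,r)\to(p_c,\infty)$, pass to a subsequence on which $\xi_{r+j}/|\xi_r|\to x_j$ for every $j\in\Z$. Then $|x_0|=1$ and $|x_j|\le\max(1,e^{-\eta'j})$. By \eqref{eq:forward}, \eqref{eq:fading} and dominated convergence,
\[
x_i=\sum_{j\ge1}P_jx_{i-j}\qquad(i\in\Z).
\]
The shift $(\tau x)_i=x_{i-1}$ has norm at most $e^{\eta'}$ on the space of sequences with this growth bound. Multiplying by the adjugate matrix gives $D(\tau)x=0$. Factor $D$ as a polynomial with zeros in $0<|s|\le1$ times a function with no zeros in $|s|\le e^{\eta'}$, and invert the second factor. It follows that each coordinate of $x_i$ is a finite combination of terms $i^\ell\lambda^i$ with $|\lambda|\ge1$. By monotonicity it converges as $i\to+\infty$, so it is constant.

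Now subtract the values of any relation at $(p,0,\bar y_{p,0,\infty})$ and $(p,0,Y_{p,0,r})$, divide by $|\xi_r|$, and pass to the limit in the same way. This shows that $(0,x_0)$ is a tangent vector, so $x_j=\be/|\be|$ for all $j$.

In particular $|\xi_{r+1}|/|\xi_r|\to1$ along records. So there is $r_0$ such that, for $p$ near $p_c$, every record $r\ge r_0$ is followed by the record $r+1$. By \eqref{eq:inputs} there is $r_1$ with $e^{\eta'r_1}m_{r_1}>e^{\eta'r_0}$ at $p_c$, and hence for $p$ near $p_c$. Since $|\xi_j|\le1$, the maximum of $e^{\eta'j}|\xi_j|$ over $j\le r_1$ is attained in $(r_0,r_1]$. That point is a record, so every $r\ge r_1$ is a record. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:radius}]
Let $G_j(p,m)$ be the derivative of $\mathbf g$ in $Y_j$ at $(p,\cH(p,m),\bar{\mathbf y}(p,m))$, and put
\[
\widehat G_{p,m}(s)=\sum_{j\ge0}G_j(p,m)s^j\qquad(|s|<e^\eta).
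\]
By the choice of $\mathbf g$, the $k\times k$ matrix $\widehat G_{p_c,0}(1)$ has first row zero and kernel spanned by $\be$. Expanding $g_1(p_c,\cH(p_c,m),\bar{\mathbf y}(p_c,m))=0$ to order $m^2$ gives $\frac12D_Y^2g_1(*)(\bar\be,\bar\be)=-\beta$.

Write $\theta=M_o(p,0)=\bP_p(|K_o|=\infty)$. Expand $\mathbf g(p,0,Y_{p,0,r})=O(e^{-\eta r/2})$ to second order about $\bar y_{p,0,\infty}=\bar{\mathbf y}(p,\theta)$, where $\mathbf g$ vanishes. By \eqref{eq:fading} and Lemma \ref{lem:direction}, the third-order remainder is $O(m_r^3)$, and the truncation errors are $O(e^{-\eta r/2})=O(m_r^4)$. Hence
\begin{equation}\label{eq:taylor}
\sum_{j\ge0}G_j(p,\theta)\,\xi_{r-j}=\Bigl(\tfrac12D_Y^2\mathbf g(*)(\bar\be,\bar\be)+o(1)\Bigr)m_r^2.
\end{equation}

We first take $p=p_c$. Write the first row of $\widehat G_{p_c,0}(s)$ as $(1-s)\sum_j\mathbf u_js^j$. Set $\gamma=\sum_j\mathbf u_j\be$ and $u_r=\sum_j\mathbf u_j\xi_{r-j}$, so that $u_r=(\gamma+o(1))m_r$. The first row of \eqref{eq:taylor} reads $u_r-u_{r-1}=-(\beta+o(1))m_r^2$. By \eqref{eq:inputs}, $u_r\sim\beta\sum_{j>r}m_j^2\asymp m_r$. Thus $\gamma>0$.

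The other rows of $\widehat G_{p_c,0}(1)$ span the annihilator of $\be$. Since $\gamma\ne0$, the zero of $\det\widehat G_{p_c,0}(s)$ at $s=1$ is therefore simple. It continues to a zero $s=e^{\kappa(p,m)}$ of $\det\widehat G_{p,m}$, with $\kappa$ holomorphic and real for real arguments. Let $\mathbf l(p,m)$ be the corresponding left null vector with first entry $1$. It is holomorphic, and equals $(1,0,\dots,0)$ at $(p_c,0)$. We may factor
\begin{equation}\label{eq:factor}
\mathbf l(p,m)\widehat G_{p,m}(s)=\bigl(1-e^{-\kappa(p,m)}s\bigr)\sum_{j\ge0}\mathbf u_j(p,m)s^j,
\end{equation}
where the series is jointly holomorphic for $|s|<e^\eta$.

Define $\kappa=\kappa(p)=\kappa(p,\theta)$ and $u_r=\sum_j\mathbf u_j(p,\theta)\xi_{r-j}$. Lemma \ref{lem:direction} gives $u_r\sim u_{r-1}\sim\gamma m_r$. Multiplying \eqref{eq:taylor} by $\mathbf l$ gives $u_r-e^{-\kappa}u_{r-1}=-(\beta+o(1))m_r^2$, and hence
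\[
\frac{e^{-\kappa r}}{u_r}-\frac{e^{-\kappa(r-1)}}{u_{r-1}}=\Bigl(\frac{\beta}{\gamma^2}+o(1)\Bigr)e^{-\kappa r}.
\]
Sum this from a large fixed value of $r$. The initial term is negligible, because $\sum_{j=1}^re^{-\kappa j}\sim(1-e^{-\kappa r})/\kappa\to\infty$. We conclude that
\[
m_r\sim\frac\gamma\beta\,\frac{\kappa}{e^{\kappa r}-1}.
\]
By Lemma \ref{lem:direction}, the asserted formula holds with $B_v=\be_v\gamma/\beta$.

It remains to study $\kappa(p)$. For $p\le p_c$ we have $\theta=0$. For $p>p_c$, $\theta$ is the root of $\cH(p,m)/m$ near $0$, which by \eqref{eq:normal} is analytic in $p$ and asymptotic to $\alpha(p-p_c)/\beta$. This gives the analytic extensions, and shows that $\partial_m\cH(p,\theta)\sim\alpha|p-p_c|$ on both sides. Finally, differentiate $\mathbf g(p,\cH,\bar{\mathbf y})=0$ in $m$, multiply by $\mathbf l$, and use \eqref{eq:factor} at $s=1$. This yields $\partial_m\cH(p,\theta)\sim\gamma(1-e^{-\kappa})$, so $\kappa(p)\sim\alpha|p-p_c|/\gamma$.
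\end{proof}

\section{Perspectives away from criticality}\label{sec:away}

The following argument resembles the analysis of return probabilities on free products, for which see e.g.\ \cite{CG}.

\begin{proof}[Proof of Proposition \ref{prop:example}]
Each vertex lies in one copy of $\Z^2$ and is incident to one further edge, which is a bridge. Let $g(u)=\sum_n\bP_p^{\Z^2}(|K_0|=n)u^{n-1}$. For $1/2<p<1$ its coefficients are $\exp[-\Theta(\sqrt n)]$ \cite[Theorems 8.61 and 8.65]{Gr}. So $g$ has radius of convergence $1$, and all its derivatives are finite at $1$. A Peierls bound gives $g'(1)=O((1-p)^4)$ as $p\uparrow1$.

Let $u(z)$ be the generating function that counts a vertex together with the part of its cluster beyond its bridge, on the event that this part is finite. Then
\[
u=(1-p)z+pz^2g(u),\qquad\mathscr G_p(z)=u\,g(u),
\]
and for $z\ge0$ the value $u(z)$ is the limit of the iterates of the first equation started from $0$.

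Let $z_*\le1/(1-p)$ be the positive root of $(1-p)z+pg(1)z^2=1$. For $p$ near $1$ we have $pz_*^2g'(1)<1$, so the iteration is a uniform contraction of $[0,1]$ for $0\le z\le z_*$. Hence $u(z_*)=1$. By implicit differentiation, every derivative of $u$, and thus of $\mathscr G_p$, is bounded on $[0,z_*)$. For $z>z_*$ we have $u(z)>1$, so $\mathscr G_p(z)=\infty$.

The asymptotics in the statement would therefore force $e^\zeta=z_*$. But $\sum_nn^jz_*^n\bP_p(|K_v|=n)<\infty$ for every $j$, which excludes every exponent $b$.
\end{proof}

This example leaves open whether the $n^{-3/2}$ law holds for all $0<p<p_c$ on every nonamenable quasi-transitive graph. We also do not know whether Theorem \ref{thm:radius} holds for the extrinsic radius. Our proof uses the fact that intrinsic distances add at a cut vertex of the cluster, and distances in $G$ do not.

\section*{Glossary of notation}

\begin{tabular}{ll}
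$K_X^A$ & Vertices joined to $X$ by open paths avoiding $A$ (Section 2).\\
$\rho(S)$, $\bar S$ & Corrected size and saturation of $S$ (Section 2.1).\\
$\sN_S$, $n_p(S)$ & The event $\Hull(S)=S$ and its probability (Section 2.2).\\
$Z$, $W$ & Probabilities that clusters and branches are white (Section 3.1).\\
$y$, $Y$, $\cW$ & Values on small states, and the map recovering $W$ (Section 3.3).\\
$\phi$, $\be$ & Linearisation of $1-Z$, and the tangent direction (Section 4).\\
$\cH$ & The field $h$ as a function of $p$ and $M_o$ (Section 5).
\end{tabular}

\end{document}
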